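# Changing the lift: independence of ℓ for abelian varieties at all places, and p-adic lifting of Hodge classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil–Deligne representations of an abelian variety, with values in its motivic Galois group, are independent of $\ell$ at every finite place, including $\ell=p$. Kisin and Zhou proved this for semistable reduction and a connected group; we remove both hypotheses. The same method, combined with the Hodge conjecture for CM abelian varieties, gives the $p$-adic variational Hodge conjecture for abelian schemes with Hodge classes in place of cycles on the generic fibre.

## 1. Results

### 1.1. Independence of $\ell$

Let $A$ be an abelian variety over a number field $E$, with $\bar E\subset\mathbb C$. Let $G$ be its motivic Galois group for absolute Hodge cycles. The identity component $G^\circ$ is the Mumford–Tate group, and Galois acts on the $\ell$-adic Tate module through $G(\mathbb Q_\ell)$ [DMOS].

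Fix a place of $\bar E$ above $p$. Let $K$ be the completion of $E$, with Weil group $W_K$. Each prime $\ell$, together with an embedding of $\mathbb Q_\ell$ in $\mathbb C$ (of $\mathbb Q_p^{\rm ur}$ if $\ell=p$), gives a Weil–Deligne representation
$$\rho:W_K\to G(\mathbb C),\qquad N\in\operatorname{Lie}G_{\mathbb C},$$
well defined up to $G^\circ(\mathbb C)$-conjugacy. A conjecture going back to Serre [Se, 12.6] and Fontaine predicts that its class is defined over $\mathbb Q$ and independent of $\ell$; see [KZ2, Conjecture 1.1].

The following was known.

- The statement is classical after composing with $G\to\mathrm{GL}_{2g}$ (Weil, Deligne, Raynaud; see [Ra], and [CI] for $\ell=p$).
- Noot [No] treated semistable places, with a neatness hypothesis and a coarser equivalence relation.
- For connected $G$, Kisin and Zhou proved it at odd places of good reduction [KZ1], and then at all semistable places, including $\ell=p$ [KZ2, Theorem 1.2].

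The last result is the strongest I know of; see also the account in [IZ]. Kisin and Zhou state that it is not clear how to remove semistability. They point to the fact that homomorphisms to $G$ can be conjugate element by element without being conjugate.

**Theorem A.** *For every abelian variety and every finite place, the $G^\circ(\mathbb C)$-conjugacy class of $(\rho,N)$ is independent of $\ell$, including $\ell=p$, and of the embedding. In particular it is stable under $\operatorname{Aut}(\mathbb C)$, that is, defined over $\mathbb Q$.*

*The same holds if $E$ is a finite extension of $\mathbb Q_p$. It also holds for every absolute Hodge motive over $E$ which, over $\bar E$, lies in the Tannakian category generated by abelian varieties.*

There is no condition on $p$ or on the ramification, and $G$ may be disconnected. So no extension of $E$ is needed.

### 1.2. Lifting cycle classes

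The $p$-adic variational Hodge conjecture of Fontaine and Messing concerns a cycle of codimension $r$ on the special fibre of a smooth projective scheme. It predicts that its crystalline class is algebraic on the generic fibre if and only if it lies in $\mathrm{Fil}^r$ [BEK, Conjecture 1.2]. This is known for divisors [BO]. In higher codimension the condition gives a formal lift in $K$-theory [BEK, AMMN]. To my knowledge it was not known to give even a Hodge class.

The next two statements use the Hodge conjecture for complex CM abelian varieties, which I denote **(HC$_{\rm CM}$)**. It is the main theorem of the preprint [OAI], and I use it as a black box. Theorem A does not use it.

**Theorem B.** *Assume (HC$_{\rm CM}$). Let $A$ be an abelian variety with good reduction over a finite extension of $\mathbb Q_p$ or $\breve{\mathbb Q}_p$. Let $\delta$ be a $\mathbb Q$-cycle of codimension $r$ on the geometric special fibre. Its crystalline class lies in $\mathrm{Fil}^r$ if and only if there is an absolute Hodge class on the geometric generic fibre that specializes to the class of $\delta$, in crystalline cohomology and in $\ell$-adic cohomology for all $\ell\ne p$.*

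**Corollary C.** *Assume (HC$_{\rm CM}$). The Fontaine–Messing conjecture holds for these abelian schemes in relative dimension at most $5$. Its truth for all of them, for all $p$, is equivalent to the Hodge conjecture for complex abelian varieties.*

### 1.3. Method and credit

The starting point is Volkov's description [Vo, §4] of an elliptic curve with potentially good reduction. Such a curve is a special fibre, an action of inertia by automorphisms of that fibre, and a filtration. The Weil–Deligne representation sees only the first two, and Serre–Tate theory allows one to change the third.

We change the filtration while keeping track of Hodge classes. This yields a single isomorphism between any two realizations that respects Hodge classes and all endomorphisms of the special fibre. It therefore conjugates the whole Weil group at once.

Several other ideas are borrowed.

- Section 3 uses connectedness of period domains [GL], as Gleason, Lim and Xu do to uniformize isogeny classes [GLX].
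- Section 4 builds CM lifts from a maximal torus, following Kisin [Ki2]. Totally real extensions are used in [KZ1], and the inequality between filtrations is in the style of [To].
- Theorem 5.1 is a form of Milne's rationality conjecture. It can also be deduced from (HC$_{\rm CM}$) and CM lifting, along the lines of [Mi3], so I do not claim its statement as new. Our proof needs no case of the Hodge conjecture. Its reduction to determinants imitates the reduction to Weil classes of Deligne and André.
- Proposition 6.1 is closely related to Madapusi's rationality theorem for degenerations [Mad].

## 2. Conventions and standard facts

Let $k=\bar{\mathbb F}_p$, and let $\Omega$ be an algebraic closure of $\breve{\mathbb Q}_p=W(k)[1/p]$. Fix an identification $\Omega=\mathbb C$. The letter $L$ denotes a finite extension of $\breve{\mathbb Q}_p$ in $\Omega$, enlarged when necessary. Abelian varieties are polarized and considered up to isogeny.

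For $A/\Omega$, write $V_B,V_\ell,V_{\rm dR}$ for first homology, and $\mathrm{Fil}(A)\subset V_{\rm dR}$ for the Hodge filtration. Put $D=D_{\rm st}(V_p)$. This is a $\breve{\mathbb Q}_p$-space with Frobenius $\varphi$, and
$$D\otimes\Omega=V_{\rm dR}=V_B\otimes\mathbb C.$$
If $A$ has good reduction $A_0/k$, then $D$ is the rational Dieudonné module of $A_0$.

A *tensor* is a $2r$-linear form $V^{2r}\to\mathbb Q(r)$, or its analogue in another realization. The group $\mathrm{GSp}(V)$ acts on tensors, with the multiplier acting on $\mathbb Q(1)$. Through the polarization, maps between tensor powers of $V$ of the same weight are also tensors. A *Hodge tensor* is a rational tensor of type $(0,0)$.

**(F1)** Hodge tensors are absolute Hodge. They are unchanged by extension of algebraically closed base fields, and are defined over a finite extension of any field of definition of $A$. The stabilizer in $\mathrm{GSp}(V_B)$ of any set of Hodge tensors is reductive. The stabilizer of all of them is $\mathrm{MT}(A)$. See [DMOS, I, §§2–3].

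**(F2)** The $p$-adic comparison takes the realization $s_p$ of a Hodge tensor to a tensor $s_D$ with $\varphi s_D=s_D$, $Ns_D=0$ and $s_D\otimes1=s_{\rm dR}$ (Blasius–Wintenberger [Bl]). The de Rham comparison holds over smooth rigid bases, compatibly with connections, filtrations and pullback [Sc].

Blasius works over number fields. The general case follows because both tensors are horizontal on the Hodge locus and agree at its algebraic points; compare [DLLZ, §5].

**(F3)** A *lift* of $A_0$ is an abelian variety $A'/\Omega$ with good reduction and a polarized quasi-isogeny $A'_0\to A_0$. The map $A'\mapsto\mathrm{Fil}(A')$ is a bijection from lifts, up to isogeny, to weakly admissible Lagrangian subspaces of $D\otimes\Omega$. An element of $\operatorname{End}^0(A_0)$ lifts exactly when it preserves this subspace. This follows from Serre–Tate theory and the classification of $p$-divisible groups up to isogeny [Ki1, 2.2.6].

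All lifts share $D$, and $V_\ell$ for $\ell\ne p$. We say that a Hodge tensor on one lift *transfers* to another if that lift has a Hodge tensor with the same realizations in these spaces.

**(F4)** Let $B$ have potentially good reduction over a finite extension $K$ of $\mathbb Q_p$. There is a homomorphism $\iota:W_K\to\operatorname{End}^0(B_0)^\times$ that induces $\rho$ for every $\ell$, including $p$. It is the semilinear action on the special fibre, made linear by a power of Frobenius. See [ST], [Vo, §4.3] and [CDT, Appendix B].

## 3. Transfer of Hodge tensors

**Lemma 3.1.** *Let $R$ be a smooth connected affinoid $L$-algebra, $\mathcal A/R$ a polarized abelian scheme, $x$ an $\Omega$-point, and $s$ a Hodge tensor on $\mathcal A_x$. Suppose $s_{\rm dR}$ extends to a horizontal tensor $\tilde s$ over $R$ that lies in $\mathrm{Fil}^0$.*

*Then there are a domain $R'\supset R$ finite over $R$, a point $x'$ above $x$, and tensors $\tilde s_\ell$ on the lisse sheaves $V_\ell(\mathcal A_{R'})$ for all $\ell$, with the following properties. We have $\tilde s_\ell(x')=s_\ell$, and $(\tilde s,(\tilde s_\ell))$ is absolute Hodge at every geometric point of $\operatorname{Spec}R'$.*

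*Proof.* Enlarge $L$ and replace $R$ by a connected finite étale cover. We may then assume that $x$ is rational and that $\mathcal A$ is pulled back from a fine moduli scheme $\mathcal S$.

Over $\mathbb C=\Omega$, consider the locus of pairs formed by a point of $\mathcal S$ and a Hodge tensor there. Let $Z$ be its connected component through $(\mathcal A_x,s)$. It is a connected Shimura variety, smooth and algebraic, and it is finite and unramified over $\mathcal S$ (see [DMOS, I, §6] and [CDK]).

After enlarging $L$, both $Z$ and the realizations of its tautological tensor descend to $L$. For the $\ell$-adic realizations, this holds because $Z$ is connected and $s_\ell$ is Galois invariant. By (F1) and Deligne's Principle B, they are absolute Hodge at every geometric point.

Let $\hat s$ be the horizontal extension of $s_{\rm dR}$ to the completed local ring of $\mathcal S$, and let $J$ be the ideal of the condition $\hat s\in\mathrm{Fil}^0$. Over $\mathbb C$, $\hat s$ is the Taylor expansion of the flat section $s_B$. Hence $\sqrt J$ defines the branch of $Z$ through $(\mathcal A_x,s)$.

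The pullback of $\hat s$ to $\hat R_x$ is $\tilde s$, since both are horizontal and they agree at $x$. So $J$ vanishes in the reduced ring $\hat R_x$, and $\operatorname{Spec}\hat R_x\to\mathcal S$ lifts to $Z$.

Let $R'$ be the image in $\hat R_x$ of the coordinate ring of $\operatorname{Spec}R\times_{\mathcal S}Z$. Pull the tautological tensors back to $R'$. The de Rham one equals $\tilde s$, because it does so in $\hat R_x$. ∎

**Proposition 3.2.** *Let $A/\Omega$ have good reduction. Let $H\subset\mathrm{GSp}(V_B(A))$ be a connected reductive $\mathbb Q$-group containing $\mathrm{MT}(A)$. Let $A'$ be a lift of $A_0$ with $\mathrm{Fil}(A')\in H(\mathbb C)\cdot\mathrm{Fil}(A)$. Then every $H$-invariant rational tensor $s$ transfers to $A'$.*

*Proof.* Let $\mathrm{Gr}$ be the Grassmannian of $D$, and let $\mathcal F\subset\mathrm{Gr}_L$ be the flag variety with $\mathcal F(\Omega)=H(\mathbb C)\cdot\mathrm{Fil}(A)$. Let $\mathcal M$ be the generic fibre of the Rapoport–Zink space of $A_0[p^\infty]$, without extra structure. The period map $\mathcal M\to\mathrm{Gr}$ is étale, and its image is the admissible locus $\mathrm{Gr}^a$ ([RZ, Chapter 5], [SW, §6.2]). Put $\mathcal F^a=\mathcal F\cap\mathrm{Gr}^a$.

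*Step 1: $\mathcal F^a$ is connected.* For large $L$, the crystalline representation $V_p(A)$ takes values in $H(\mathbb Q_p)$. It therefore defines a local Shimura datum for $H_{\mathbb Q_p}$. Its flag variety is $\mathcal F$, and its admissible locus contains $\mathrm{Fil}(A)$.

That admissible locus is $\mathcal F^a$. Indeed, an $H$-bundle on the Fargues–Fontaine curve is trivial exactly when its Newton and Kottwitz invariants vanish [Fa]. The first can be tested in a faithful representation, and the second is constant on $\mathcal F$.

Gleason and Lourenço prove that the admissible locus of every local Shimura datum is geometrically connected [GL, Theorem 1.1].

*Step 2: families.* Cover $\mathcal M\times_{\mathrm{Gr}}\mathcal F$ by connected affinoids $\operatorname{Spa}R$ that come from maps of $\operatorname{Spf}R^\circ$ to the Rapoport–Zink space. They are étale over $\mathcal F$, hence smooth.

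By Serre–Tate, the $p$-divisible group over $R^\circ$ belongs to a formal abelian scheme $\mathcal A$ that is quasi-isogenous modulo $p$ to $A_0$. Its Hodge filtration is Lagrangian. By Grothendieck–Messing a multiple of the polarization lifts, so $\mathcal A$ is algebraic.

The quasi-isogeny makes $V_\ell(\mathcal A)$ constant for $\ell\neq p$. It also gives a horizontal identification $V_{\rm dR}(\mathcal A/R)=D\otimes R$, under which the Hodge filtration is given by the period map. Thus $s_D\otimes1$ is horizontal. It lies in $\mathrm{Fil}^0$ because $s$ is $H$-invariant.

*Step 3: conclusion.* Call an $\Omega$-point of $\mathcal F^a$ *good* if $s$ transfers to the corresponding lift. Suppose one $\Omega$-point of $\operatorname{Spa}R$ has good image, and apply Lemma 3.1 there. For $\ell\ne p$ the section $\tilde s_\ell$ is constant, and every $\Omega$-point of $R$ lifts to $R'$. Hence all $\Omega$-points of $\operatorname{Spa}R$ have good image.

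The images of these affinoids and the images of the remaining ones form two open sets that cover $\mathcal F^a$. They share no classical point, so they are disjoint. The first contains $\mathrm{Fil}(A)$, so by Step 1 it is everything. ∎

## 4. CM lifts after tensoring with a totally real field

For a totally real field $F$, let $A\otimes F$ be the abelian variety with homology $V\otimes_{\mathbb Q}F$; it is a power of $A$. For a tensor $s$ put
$$s_F(v_1\otimes a_1,\dots,v_{2r}\otimes a_{2r})=s(v_1,\dots,v_{2r})\operatorname{Tr}_{F/\mathbb Q}(a_1\cdots a_{2r}).$$
This formula also defines the polarization. Over $\Omega$, the space $D\otimes F$ is a sum of copies of $D\otimes\Omega$ indexed by the embeddings $\tau:F\to\Omega$, and $s_F=\bigoplus_\tau s$.

Let $A$ have good reduction. Consider a family of tensors on $D$ that are fixed by $\varphi$ and lie in $\mathrm{Fil}^0$. Let $H\subset\mathrm{GSp}(D)$ be the identity component of their stabilizer.

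These tensors are morphisms in the Tannakian category of weakly admissible filtered isocrystals. Hence the slope cocharacter $\nu$ factors through $H$, and the Hodge filtration is split by a cocharacter $\mu$ of $H_\Omega$.

**Proposition 4.1.** *Suppose that $H$ is reductive and has a maximal torus coming from a $\mathbb Q$-torus $T$ of self-quasi-isogenies of $A_0$. Then there are a totally real field $F$ and a CM lift $A'$ of $A_0\otimes F$ such that:*

1. *$T_F=\operatorname{Res}_{F/\mathbb Q}T$ acts on $A'$;*
2. *$\mathrm{Fil}(A')$ is split by a cocharacter $\mu_F=(\mu_\tau)$ of $T_F$, with each $\mu_\tau$ conjugate to $\mu$ under $H^{\rm der}(\Omega)$.*

*Proof.* Let $\Gamma=\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ and $X=X_*(T)_{\mathbb Q}$. A bar denotes the $\Gamma$-average.

The multiset of weights of a $T$-stable sub-isocrystal is $\Gamma$-stable, because elements of $T(\mathbb Q_p)$ commute with $\varphi$ and so have characteristic polynomials over $\mathbb Q_p$. Conversely, a $\Gamma$-stable set of weights cuts out a sub-isocrystal, since its projector lies in $\operatorname{End}^0(A_0)\otimes\mathbb Q_p$.

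The cocharacter $\nu$ commutes with the maximal torus $T$, so $\nu\in X$. The first remark, applied to the isoclinic parts, shows that $\nu\in X^\Gamma$.

Define a positive definite $\Gamma$-invariant form on $X$ by
$$(\lambda,\lambda')=\sum_\chi\langle\chi,\lambda\rangle\langle\chi,\lambda'\rangle,$$
where $\chi$ runs over the weights of $D$ with multiplicity. Let $\Sigma$ be the finite set of cocharacters of $T$ conjugate to $\mu$ in $H$.

*Claim: $\nu$ lies in the convex hull of $\{\bar\mu':\mu'\in\Sigma\}$.*

Let $\lambda\in X_*(T)^\Gamma$. The sum $D^{\ge a}$ of the weight spaces with $\langle\chi,\lambda\rangle\ge a$ is a sub-isocrystal. By the Bruhat decomposition, some element of the parabolic subgroup preserving all $D^{\ge a}$ carries the Hodge filtration to the one split by some $\mu'\in\Sigma$. Weak admissibility then gives
$$\sum_{\langle\chi,\lambda\rangle\ge a}\langle\chi,\mu'-\nu\rangle=t_H(D^{\ge a})-t_N(D^{\ge a})\le0,$$
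with equality for $a\ll0$. Summing over $a\in\mathbb Z$ gives $(\lambda,\mu'-\nu)\le0$, hence $(\lambda,\bar\mu'-\nu)\le0$. So no rational hyperplane in $X^\Gamma$ strictly separates $\nu$ from all the $\bar\mu'$. This proves the claim.

Write $\nu=\frac1m\sum_{j=1}^m\bar\mu_j$ with $\mu_j\in\Sigma$, allowing repetitions. Let $L_0/\mathbb Q_p$ be a finite Galois extension splitting $T$. By Krasner's lemma and weak approximation, choose a totally real $F$ such that $F\otimes\mathbb Q_p$ is a field of degree $m$ over $L_0$.

Each embedding of $L_0$ has $m$ extensions $\tau$. Assign $\mu_1,\dots,\mu_m$ to them. This defines $\mu_F=(\mu_\tau)$.

The group $\operatorname{Gal}(\bar{\mathbb Q}_p/L_0)$ fixes $X$ and is transitive on each set of $m$ extensions. Averaging first over this group and then over $\Gamma$ gives $\bar\mu_F=(\nu)_\tau$. This is the slope cocharacter of $D\otimes F$.

Give $D\otimes F$ the Lagrangian filtration split by $\mu_F$. The sum of the weights of a $T_F$-stable sub-isocrystal is $\Gamma$-invariant, so such a sub-isocrystal has $t_H=t_N$. The Harder–Narasimhan filtration is stable under the Zariski dense subgroup $T_F(\mathbb Q_p)$, so it is trivial. Thus the filtration is weakly admissible, and (F3) gives a lift $A'$.

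Finally, $T_F$ lies in the units of a maximal étale subalgebra of $\operatorname{End}^0(A_0\otimes F)$. By Tate's theorem this algebra has degree $2\dim A'$. It commutes with $\mu_F$, so it lifts, and $A'$ has CM. ∎

## 5. Good reduction

Fix an algebraically closed field $\Lambda$ of characteristic zero. A *realization* $\omega$ is $V_\ell\otimes\Lambda$ with $\ell\ne p$, or $D\otimes\Lambda$, for some embedding of the coefficient field. We fix a basis of $\omega(\mathbb Q(1))$, so that tensors become $\Lambda$-valued forms.

Any two fibre functors over $\Lambda$ on the category generated by $A$ are isomorphic. After scaling, there is thus an isomorphism $\omega(A)\to\omega'(A)$ preserving all Hodge tensors.

**Theorem 5.1.** *If $A/\Omega$ has good reduction, this isomorphism can be chosen to commute with $\operatorname{End}^0(A_0)$.*

Let $\mathcal E$ be a Galois CM field. "CM by $\mathcal E$" means that $V_B$ has dimension one over $\mathcal E$. Such abelian varieties have good reduction [ST].

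**Lemma 5.2.** *Let $C=\prod_{a=1}^nC_a$ and $C'=\prod_{a=1}^nC'_a$, where all factors have CM by $\mathcal E$. Let $f_a:C'_{a,0}\to C_{a,0}$ be $\mathcal E$-linear quasi-isogenies. Suppose $\mathrm{Fil}(C')\cong\mathrm{Fil}(C)$ as $\mathcal E\otimes\Omega$-modules. Then*
$$\textstyle\bigotimes_{\mathcal E}f_a:\ \det_{\mathcal E}V(C')\longrightarrow\det_{\mathcal E}V(C)$$
*is induced in all realizations by a single morphism of Hodge structures.*

*Proof.* Choose polarizations of the $C_a$ that induce complex conjugation on $\mathcal E$. They make $V_B(C)$ a hermitian space, with special unitary group $\mathrm{SU}$. Consider the connected reductive group
$$H=(\mathrm{SU}\times1)\cdot\Delta\mathrm{MT}(C)\subset\mathrm{GSp}(V_B(C\times C)),$$
where $\Delta$ is the diagonal embedding. It contains $\mathrm{MT}(C\times C)$. It fixes the identity map from $\det_{\mathcal E}$ of the first factor to $\det_{\mathcal E}$ of the second.

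Transport $\mathrm{Fil}(C')$ by the $f_a$. In each factor it is a sum of eigenlines indexed by a CM type, so it is Lagrangian. Hence $C'\times C$ is a lift of $C_0\times C_0$.

The group $\mathrm{SU}(\mathbb C)$ is a product of special linear groups, one for each conjugate pair of embeddings of $\mathcal E$. It is transitive on the $\mathcal E$-stable Lagrangians of a given module type. Proposition 3.2 therefore transfers the identity map to $C'\times C$. ∎

*Proof of Theorem 5.1. Step 1: the CM case.* Let $P_1,\dots,P_h$ represent the $\mathcal E$-isogeny classes with CM by $\mathcal E$, and put $P=\prod P_i$. Every CM abelian variety is a factor of a power of such a $P$, so it suffices to treat $P$.

Choose $\theta_0:\omega(P)\to\omega'(P)$ preserving Hodge tensors, and fix $\sigma:\mathcal E\to\Lambda$. The torus $S=\mathrm{MT}(P)$ acts on the eigenline $\omega(P_i)_\sigma$ by a character $\chi_i$.

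Write $i\sim j$ if there is an $\mathcal E$-linear quasi-isogeny $f:P_{i,0}\to P_{j,0}$. Such an $f$ is unique up to $\mathcal E^\times$. Define $c_{ji}\in\Lambda^\times$ by
$$\omega'(f)\,\theta_0=c_{ji}\,\theta_0\,\omega(f)\quad\text{on }\omega(P_i)_\sigma.$$
It does not depend on $f$, and $c_{lj}c_{ji}=c_{li}$.

Suppose $\sum_a(\chi_{j_a}-\chi_{i_a})=0$ with $i_a\sim j_a$. The torus $S$ acts on the determinants over $\mathcal E$ of $\prod P_{i_a}$ and $\prod P_{j_a}$ through two $\mathbb Q$-homomorphisms to $\operatorname{Res}_{\mathcal E/\mathbb Q}\mathbb G_m$. Their $\sigma$-components agree, so they are equal.

Evaluating them on the Hodge cocharacter shows that the two products satisfy the hypothesis of Lemma 5.2. Since $\theta_0$ commutes with morphisms of Hodge structures, we get $\prod_ac_{j_ai_a}=1$.

Thus $\chi_j-\chi_i\mapsto c_{ji}$ is a well-defined homomorphism on a subgroup of $X^*(S)$. As $\Lambda^\times$ is divisible, it extends to a point $t\in S(\Lambda)$. Put $\theta=\theta_0t$, and multiply by a scalar so that $\theta$ preserves Hodge tensors. Then $\theta$ commutes with all $\mathcal E$-linear $f$ on the $\sigma$-eigenlines.

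Since $\mathcal E$ is Galois, every homomorphism $P_{i,0}\to P_{j,0}$ is a sum of semilinear ones. A nonzero semilinear one is a quasi-isogeny.

Given such a map and an eigenline, twist the two $\mathcal E$-actions so that the map becomes linear and the line becomes the $\sigma$-eigenline. The twisted varieties are $\mathcal E$-isogenous over $\Omega$ to members of our list, and $\theta$ commutes with those isogenies. So $\theta$ commutes with all of $\operatorname{End}^0(P_0)$.

*Step 2: the general case.* Put $G=\mathrm{MT}(A)$. We use Tate's theorem with Hodge tensors, due to Kisin, Madapusi and Shin [KMS, §2.1 and Theorem 6.4.1], for the Shimura datum of $G$:

> The self-quasi-isogenies of $A_0$ that fix the $\ell$-adic and crystalline realizations of the tensors defining $G$ form a reductive $\mathbb Q$-group of the same rank as $G$.

A maximal torus of this group satisfies the hypothesis of Proposition 4.1 for the family of all $s_D$. We obtain $F$ and a CM lift $A'$ of $A_0\otimes F$.

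Apply Proposition 3.2 to $A\otimes F$ and the group $\Delta G\cdot\operatorname{Res}_{F/\mathbb Q}G^{\rm der}$. It shows that $s_F$ transfers to $A'$ for every Hodge tensor $s$ on $A$.

Step 1 for $A'$ gives an isomorphism $\omega(A)\otimes F\to\omega'(A)\otimes F$ that preserves every $s_F$ and commutes with
$$\operatorname{End}^0(A_0\otimes F)=\operatorname{End}^0(A_0)\otimes\operatorname{End}_{\mathbb Q}(F).$$
It therefore has the form $\theta\otimes1$, where $\theta$ commutes with $\operatorname{End}^0(A_0)$. Taking all $a_i=1$ in the definition of $s_F$ shows that $\theta$ preserves $s$. ∎

## 6. Degeneration

Let $A$ have semistable reduction over $L$, and let $\varpi$ be a uniformizer. We recall the uniformization $A^{\rm an}=\mathbb G^{\rm an}/u(Y)$; see [Ra] and [FC, Chapters II–III]. Here $\mathbb G/\mathcal O_L$ is an extension of an abelian scheme $B$ by a split torus $T$, and $Y$ is a lattice.

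For every $\ell$, $V_\ell(A)$ is the realization of the 1-motive $[u:Y\to\mathbb G]$. It has a filtration $W$. The pieces of weights $-2,-1,0$ are the realizations of the three summands of
$$\operatorname{gr}V=X_*(T)_{\mathbb Q}(1)\oplus V_B(B)\oplus Y_{\mathbb Q}.$$

Write $u(y)=u_0(y)\cdot n(y)(\varpi)$, with $u_0:Y\to\mathbb G(\mathcal O_L)$ and $n:Y\to X_*(T)$. The polarization identifies $Y_{\mathbb Q}$ with $X^*(T)_{\mathbb Q}$, compatibly with the Weil pairing. It makes $n$ a positive definite symmetric form.

The map $n$ induces an operator $\mathbf n:V_\ell(1)\to V_\ell$ of square zero, and $W$ is its monodromy filtration centred at $-1$. The Weil–Deligne operator $N$ is a nonzero multiple of $\mathbf n$; for $\ell=p$ see [CI].

**Proposition 6.1.** *Let $s$ be a Hodge tensor on $A_\Omega$. Then $s_\ell\in W_0$ for all $\ell$. There is a Hodge tensor $\operatorname{gr}s$ on $\operatorname{gr}V$ whose $\ell$-adic realization is $\operatorname{gr}(s_\ell)$ for all $\ell$, including $p$.*

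We first prove the analogue in equal characteristic zero.

**Lemma 6.2.** *Let $\mathcal G/\mathbb C[[z]]$ be a semi-abelian scheme with polarized abelian generic fibre. Let its special fibre $\mathbb G$ be an extension of $B$ by $T$. Define $W_{-2}=V_\ell(T)$ and $W_{-1}=V_\ell(\mathbb G)$, and identify $\operatorname{gr}_0$ with $X^*(T)\otimes\mathbb Q_\ell$ by the polarization.*

*Let $s$ be an absolute Hodge tensor on the geometric generic fibre, with $s_\ell\in W_0$ for one $\ell$. Then the conclusions of Proposition 6.1 hold for $s$.*

*Proof.* After replacing $z$ by a root, $s$ is defined over $\mathbb C((z))$. Descend $\mathcal G$ to a finitely generated $\mathbb C$-subalgebra of $\mathbb C[[z]]$, over whose fraction field $s$ and the polarization are defined. Resolve singularities, and lift $\operatorname{Spec}\mathbb C[[z]]$ to the resolution by properness.

We obtain a smooth variety $X$, a smooth commutative group scheme $\mathcal G/X$, and a point $x$ with $\mathcal G_x=\mathbb G$. The group $\mathcal G$ is a polarized abelian scheme over the complement $U$ of a normal crossings divisor.

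The $s_\ell$ extend over $U$. A very general complex point of $U$ is a geometric generic point over a countable field of definition. At such a point the $s_\ell$ come from one rational Hodge tensor $s_B$. This tensor is monodromy invariant because $s_\ell$ is. By the theorem of the fixed part it is Hodge everywhere on $U$.

Let $\mathbb D$ be a small polydisc around $x$. The exponential $\operatorname{Lie}\mathcal G\to\mathcal G$ is a local isomorphism, so the periods of $\mathbb G$ extend over $\mathbb D$. For $y\in\mathbb D\cap U$ this gives a map $H_1(\mathbb G,\mathbb Z)\to H_1(\mathcal G_y,\mathbb Z)$. Modulo $m$, it is the cospecialization map of the étale group scheme $\mathcal G[m]$.

Both $y$ and the geometric generic point of $\mathbb C[[z]]$ define fibre functors on finite étale covers of $U\times_X\operatorname{Spec}\mathcal O^{\rm sh}_{X,x}$. For $y$ this follows from Abhyankar's lemma. A path between them preserves $s_\ell$, the polarization and the map from $V_\ell(\mathbb G)$.

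Hence $W$ comes from a filtration of $V_B(\mathcal G_y)$ with graded space $\operatorname{gr}V$. Moreover $s_B\in W_0$, and $\operatorname{gr}(s_\ell)=\operatorname{gr}(s_B)\otimes1$ for all $\ell$. In particular $\operatorname{gr}(s_B)$ is independent of $y$.

It remains to show that $\operatorname{gr}(s_B)$ is Hodge. The map $a_y:H_1(\mathbb G,\mathbb C)\to\operatorname{Lie}\mathcal G_y$ is continuous on $\mathbb D$. At $x$, and so near $x$, it is surjective, and it is injective on $H_1(T,\mathbb C)$.

Consequently $\mathrm{Fil}(\mathcal G_y)$ meets $W_{-2}$ trivially and surjects onto $\operatorname{gr}_0$. On $\operatorname{gr}_{-1}$ it induces the image of $\ker a_y$, which tends to $\mathrm{Fil}(B)$ as $y\to x$.

For each $y$, the tensor $\operatorname{gr}(s_B)$ lies in $\mathrm{Fil}^0$ of the induced filtration. Passing to the limit, it lies in $\mathrm{Fil}^0$ for the Hodge structure $\operatorname{gr}V$. It is rational of weight zero, so it is Hodge. ∎

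*Proof of Proposition 6.1.* Enlarge $L$ so that $s$ is defined over it. Over $\mathcal O_L[[z]]$, keep $\mathbb G$, $Y$ and the polarization data, and replace the periods by
$$u_z(y)=u_0(y)\cdot n(y)(z).$$
Since $n$ is symmetric and positive definite, these are polarized degeneration data for the ideal $(z)$.

Mumford's construction [FC, III, §§5 and 7] gives a semi-abelian scheme $\mathcal G$ that equals $\mathbb G$ modulo $z$ and is abelian where $z$ is invertible. The construction is compatible with base change, so its generic fibre at $z=\varpi$ is $A$. Over $\mathcal O_L[[z]][1/pz]$, its Tate modules are those of $[u_z:Y\to\mathbb G]$.

This 1-motive is pulled back from $\mathbb G_{m,L}$. With base point $\varpi$, its monodromy therefore factors through $\hat{\mathbb Z}(1)\rtimes\operatorname{Gal}(\Omega/L)$, where $a\in\hat{\mathbb Z}(1)$ acts by $\exp(a\mathbf n)$.

By (F2) we have $Ns_D=0$, so $\mathbf ns_p=0$. It follows that $s_p\in W_0$ and that $s_p$ extends over the whole family.

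Restrict to the disc $R=L\langle(z-\varpi)/\varpi^2\rangle$. The relative comparison in (F2) turns $s_p$ into a horizontal tensor in $\mathrm{Fil}^0$ that extends $s_{\rm dR}$. Lemma 3.1 gives $R'$ and tensors $\tilde s_\ell$.

The map $\mathcal O_L[[z]]\to R'$ is injective. Embed $R'$ and $\Omega((z))$ in a common algebraically closed field, over $\mathcal O_L[[z]]$. By (F1), the $\tilde s_\ell$ define an absolute Hodge tensor on the geometric generic fibre of $\mathcal G_{\Omega[[z]]}$. Its $p$-adic realization lies in $W_0$.

Lemma 6.2 gives a Hodge tensor $t$ on $\operatorname{gr}V$ such that, at this point, $\tilde s_\ell\in W_0$ and $\operatorname{gr}(\tilde s_\ell)=t_\ell$ for all $\ell$.

Since $\operatorname{Spec}R'$ is connected, $s_\ell\in W_0$. The graded sheaves are pulled back from $\operatorname{Spec}L$. The section $\operatorname{gr}(\tilde s_\ell)$ agrees with the pullback of $\operatorname{gr}(s_\ell)$ at $x'$, hence everywhere. Thus $\operatorname{gr}(s_\ell)=t_\ell$. ∎

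## 7. Proof of Theorem A

Let $A$ be defined over a finite extension $K$ of $\mathbb Q_p$, and let $\omega,\omega'$ be two realizations. We construct an isomorphism of Weil–Deligne representations $\omega(A)\to\omega'(A)$ that preserves all Hodge tensors of $A_\Omega$.

The objects $T,B,Y$ and the filtration $W$ descend to $K$ [Ra, §4.2]. Galois acts on $X_*(T)$ and $Y$ through finite groups, and $B$ has potentially good reduction. Let $w\in W_K$ act on $k$ by $x\mapsto x^{p^{\alpha(w)}}$. On
$$\operatorname{gr}\omega(A)=(X_*(T)\otimes\Lambda)\oplus\omega(B)\oplus(Y\otimes\Lambda),$$
fact (F4) gives
$$\operatorname{gr}\rho(w)=\bigl(p^{\alpha(w)}w,\ \omega(\iota(w)),\ w\bigr).\tag{7.1}$$
The operator $N$ is $c\cdot n$, from the third summand to the first, for some $c\in\Lambda^\times$.

*Splitting the filtration.* Choose $w_0$ with $\alpha(w_0)>0$ such that $w_0$ fixes all Hodge tensors and $\rho(w_0)$ is central in $\rho(W_K)$. A suitable power of any Frobenius lift has these properties.

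The eigenvalues of $\rho(w_0)$ on the three graded pieces are Weil numbers of three different weights. Its generalized eigenspaces therefore split $W$, equivariantly for $W_K$.

Each Hodge tensor $s$ is invariant under $\rho(w_0)$, so it is homogeneous of weight zero for this splitting. The splitting thus identifies $s$ with the realization of $\operatorname{gr}s$ from Proposition 6.1. For $\ell=p$ we use here that $D_{\rm pst}$ is an exact tensor functor.

*Normalizing $N$.* For $t\in\Lambda^\times$, the automorphism $(t^{-1},1,t)$ of the graded space commutes with (7.1) and fixes every tensor of weight zero. It multiplies $N$ by $t^{-2}$. So we may assume $c=1$. Do the same for $\omega'$.

*The isomorphism.* Apply Theorem 5.1 to $B$ to get $\theta_B:\omega(B)\to\omega'(B)$, and put
$$\theta=\mathrm{id}\oplus\theta_B\oplus\mathrm{id}.$$
It commutes with $N$. It commutes with all of $W_K$ by (7.1), since $\iota(w)\in\operatorname{End}^0(B_0)$.

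Evaluating $\operatorname{gr}s$ on basis vectors of $X_*(T)$ and $Y$, with the remaining arguments in $V_B(B)$, gives rational constants and Hodge tensors of $B$. These are preserved by $\theta_B$. So $\theta$ preserves every $\operatorname{gr}s$, and it is the required isomorphism.

*The $G$-valued statement.* By (F1), the Hodge tensors over $\bar E$ and over $\Omega$ are the same. The $G$-valued representation is obtained by transporting $(\rho,N)$ along an isomorphism $\omega(A)\cong V_B\otimes\Lambda$ that preserves them. So $\theta$ becomes an element of $\mathrm{MT}(A)(\Lambda)=G^\circ(\Lambda)$ that conjugates one representation to the other.

Take $\Lambda\supset\mathbb C$ large enough that the given embeddings of $\mathbb Q_p^{\rm ur}$ extend to $\breve{\mathbb Q}_p$. Conjugacy over $\Lambda$ implies conjugacy over $\mathbb C$ by the Nullstellensatz. An automorphism of $\mathbb C$ only changes the embedding, so it preserves the class.

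*Motives.* Let $M$ be a motive as in the theorem. Over a finite Galois extension $E'/E$, it lies in the category generated by a nonzero abelian variety $A'$.

An element of the motivic Galois group of $E$ that acts trivially on $H_1(\operatorname{Res}_{E'/E}A')$ lies in the motivic Galois group of $E'$ and acts trivially on $H_1(A')$. It therefore acts trivially on $M$. So the group of $M$ is a quotient of that of $\operatorname{Res}_{E'/E}A'$, and the result follows by composition. ∎

## 8. Proofs of Theorem B and Corollary C

Assume (HC$_{\rm CM}$). By Milne, abelian varieties over $k$ then satisfy the strong Tate conjecture [Mi1, Theorem 7.1] and the Hodge standard conjecture [Mi2, Theorem 3.3]. We use two consequences.

**(M1)** Numerical equivalence agrees with $\ell$-adic and with crystalline homological equivalence. If $\mathcal Z$ is the $\mathbb Q$-space of algebraic tensors of a given degree, then $\mathcal Z\otimes\Omega$ injects into the tensors on $D\otimes\Omega$.

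**(M2)** Motives of abelian varieties over $k$ form a semisimple polarized Tannakian category. In particular, tensor products of polarization forms are nondegenerate on every subobject [DMOS, II, §§4–5].

*Proof of Theorem B.* Hodge classes lie in the Hodge filtration, which gives one implication. For the other, view $\delta$ as an alternating algebraic tensor with $\delta_D\in\mathrm{Fil}^0$. Let $H^+$ be its stabilizer in $\mathrm{GSp}(D)$, with identity component $H$. We check the hypotheses of Proposition 4.1.

*$H$ is reductive.* The Lie algebra of $H\cap\mathrm{Sp}(D)$ is the realization of a motive, namely the kernel of $X\mapsto X\cdot\delta$ on $\mathfrak{sp}(h_1(A_0))$. The form induced on it by the polarization is $\pm\operatorname{tr}(XY)$. By (M2) this form is nondegenerate. The Lie algebra of the unipotent radical lies in its kernel, so it is zero.

*$H$ has a rational maximal torus.* The self-quasi-isogenies of $A_0$ act algebraically on $\mathcal Z$. Those that are similitudes and fix $\delta$ therefore form a $\mathbb Q$-group $I$.

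Let $\pi$ be the Frobenius of a model of $A_0$ over a large finite field. It is a semisimple element of $H$. By Tate's theorem, $\operatorname{End}^0(A_0)\otimes\breve{\mathbb Q}_p$ is the centralizer of $\pi$ in $\operatorname{End}(D)$. So $I_{\breve{\mathbb Q}_p}$ is the centralizer of $\pi$ in $H^+$, and has the same rank as $H$.

Take a maximal torus $T\subset I$. Proposition 4.1 gives $F$, a CM lift $A'$ and a cocharacter $\mu_F$.

*The algebraic tensor $\delta_F$ comes from a Hodge tensor on $A'$.* The similitudes in $T_F$ that fix $\delta_F$ form a $\mathbb Q$-subgroup. The cocharacter $\mu_F$ factors through it, since the $\mu_\tau$ lie in $H$ and have the same multiplier.

Up to sign convention, $\mu_F$ is the Hodge cocharacter of $A'$, because both split $\mathrm{Fil}(A')$ and commute with the CM algebra. So this $\mathbb Q$-subgroup contains $\mathrm{MT}(A')$. Hence $\delta_F$ is an $\Omega$-linear combination of de Rham realizations of Hodge tensors on $A'$.

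Those tensors are algebraic by (HC$_{\rm CM}$), so they specialize to algebraic tensors. By (M1) the combination can be taken rational, and it then holds in every realization. Thus $\delta_F$ is the specialization of a Hodge tensor $s'$ on $A'$.

*Return to $A$.* Let $H'$ be the identity component of the stabilizer of $s'$ in $\mathrm{GSp}(V_B(A'))$. By (F1) it is reductive and contains $\mathrm{MT}(A')$.

The connected group $\prod_\tau H^{\rm der}(\Omega)$ fixes $\delta_F$ and the polarization, so it lies in $H'(\mathbb C)$. One of its elements carries $\mathrm{Fil}(A')$ to $\mathrm{Fil}(A\otimes F)$. By Proposition 3.2, $s'$ transfers to $A\otimes F$.

Restrict along $v\mapsto v\otimes1$ and divide by $[F:\mathbb Q]$. The result is a Hodge class on $A_\Omega$ that specializes to $\delta$. ∎

*Proof of Corollary C.* Suppose $A_\Omega$ satisfies the Hodge conjecture. Then the class given by Theorem B is algebraic over a finite extension of the base field. If $\delta$ is defined over the residue field, averaging over Galois gives a cycle over the base field with the same de Rham class.

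The Hodge conjecture holds for abelian varieties of dimension at most $5$, by Markman's theorem [Mar] together with [MZ]. This gives the first assertion and one implication of the second.

Conversely, let $s$ be a Hodge class on a complex abelian variety $A$. Spread $A$ out to an abelian scheme over a finitely generated ring, and embed that ring in some $\mathbb Z_p$ (Cassels). Choose the identification $\Omega=\mathbb C$ compatibly.

By Step 2 of the proof of Theorem 5.1, $s_F$ transfers to a CM lift. There it is algebraic by (HC$_{\rm CM}$). So $s$ specializes to an algebraic class, and this class lies in the Hodge filtration. The Fontaine–Messing conjecture then makes $s$ algebraic. ∎
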